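\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qa}{\Q^{\mathrm{alg}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bL}{\overline{\mathcal{L}}}
\newcommand{\bH}{\overline{\mathcal{H}}}
\newcommand{\bE}{\overline{\mathcal{E}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[]{Subexponential bounds for Szpiro's conjecture\\ for curves with a rational isogeny}
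\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Szpiro's conjecture asks for $\log\Delta\ll\log N$, where $\Delta$ and $N$ are the absolute minimal discriminant and the conductor of an elliptic curve over $\Q$. The record for general curves is $\log\Delta\ll N\log\log N$, while subexponential bounds have recently been found for Frey curves. We prove $\log\Delta\ll_\epsilon N^\epsilon$, and the same bound for the Faltings height, for every elliptic curve over $\Q$ with a rational isogeny of prime degree. If the curve is also semistable, the bound becomes $\exp(O(\sqrt{\log N\log\log N}))$. The proof avoids the class numbers and regulators of the division fields. It combines the arithmetic Bogomolov inequality with the action of Frobenius at many auxiliary primes.
\end{abstract}

\maketitle

\section{Introduction}

The notations $X\ll Y$ and $X=O(Y)$ both mean that $|X|\le cY$ for some constant $c>0$. Unless we say otherwise, $c$ depends only on the parameters shown as subscripts. The logarithmic Weil height of a rational number $u$ is $h(u)$.

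Let $E$ be an elliptic curve over $\Q$, with conductor $N$, minimal discriminant of absolute value $\Delta$, and Faltings height $h(E)$ over $\Q$. Szpiro \cite{Szpiro} conjectured that
$$
\log\Delta\ll\log N\quad\mbox{(conjectural),}
$$
and Frey's height conjecture \cite{Frey} is the estimate
$$
h(E)\ll\log N\quad\mbox{(conjectural).}
$$
Since $\log\Delta\ll\max\{1,h(E)\}$ by \cite{Silverman}, each bound for $h(E)$ stated below is also a bound for $\log\Delta$.

For arbitrary $E$ the known estimates are exponentially weaker than these conjectures. Murty and Pasten \cite{MurtyPasten} proved $h(E)\ll N\log N$, and Pasten \cite{PastenSzpiro} recently sharpened this to
\begin{equation}\label{EqnGeneral}
h(E)\ll N\log\log N.
\end{equation}
He also reached the exponent $1/2+\epsilon$ for integral $j$-invariants \cite{PastenTM}.

More is known for Frey curves, and hence for their quadratic twists, which are the curves with all their $2$-torsion rational. Here Stewart and Yu \cite{StewartYu} obtained the exponent $1/3+\epsilon$. The recent work of Zhang \cite{Zhang} on the $abc$ conjecture gives $h(E)\ll_\epsilon N^\epsilon$ for these curves, and Pasten's refinement \cite{PastenABC} gives
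\begin{equation}\label{EqnFrey}
h(E)\le N^{O(1/\log\log N)}\quad\mbox{(Frey curves).}
\end{equation}

A further obstacle appears as soon as only one point of order $2$ is rational. The relevant unit equation then lives in a quadratic field which varies with $E$, and whose discriminant can be of size $N$. Bounds from linear forms in logarithms involve the product of its class number and regulator, which is then $N^{1/2+o(1)}$. The same happens for an equation $F(u)=cy^n$, where the field varies with $c$. Our main result bounds the solutions of such equations with no factor of this kind.

\begin{theorem}[Main result]\label{ThmMain} Let $F\in\Z[z]$ be monic and irreducible with $F(0)\ne0$, and let $n\ge2$. Let $u\in\Q$ with $uF(u)\ne0$. Let $R\ge3$ be an integer divisible by every prime $p$ for which $v_p(u)\ne0$ or $n\nmid v_p(F(u))$. Then for all $B\ge1$ we have
$$
\log\max\{1,h(u)\}\ll_{F,n}\sqrt{\log R\,\log\log R}+\log B+\sum_{p\,:\,|v_p(u)|>B}\log\log(3p),
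$$
with an effective implicit constant.
\end{theorem}

No condition is placed on the primes that divide the numerator of $F(u)$ with exponent a multiple of $n$. Taking for $u$ a coordinate on a modular curve, we deduce:

\begin{corollary}\label{Coro1} Let $\epsilon>0$. Every elliptic curve $E$ over $\Q$ with a rational isogeny of prime degree satisfies
$$
h(E)\ll_\epsilon N^\epsilon,
$$
with an effective implicit constant.
\end{corollary}

In particular, this applies whenever $E(\Q)$ has a non-zero torsion point. With Pasten's bound for the product of the exponents of $\Delta$ one gets more:

\begin{corollary}\label{Coro2} For each finite set of primes $S$ there is $\kappa_S>0$ with the following property. If $E$ is an elliptic curve over $\Q$ with a rational isogeny of prime degree and with no additive reduction outside $S$, then
$$
h(E)\le\exp\left(\kappa_S\sqrt{\log N\,\log\log N}\right).
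$$
\end{corollary}

This both extends and strengthens \eqref{EqnFrey}. We have not been able to remove the hypothesis on the isogeny, so we do not improve \eqref{EqnGeneral} for a general curve. The method needs a modular curve with two rational cusps, and the $j$-line has only one.

The proof constructs a vector of very small height by applying the box principle to the fractional powers $u^\lambda$. This use of fractional powers comes from \cite{Zhang,PastenABC}. The box principle gains about $\log h(u)$. We then prove a lower bound for the same height which loses only about $\frac12\log h(u)$. It comes from the arithmetic Bogomolov inequality, applied to extension classes that are killed by Frobenius modulo half of the primes.

\section{Proof of the main result}

In this section all constants are effective and may depend on $F$ and $n$, but on nothing else. Let $\theta_1,\dots,\theta_d$ be the roots of $F$; they are distinct non-zero algebraic integers. Put $\nu=1/n$ and $H=h(u)$. We may assume that $H$ is larger than any given constant.

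\subsection{A height inequality} Let $0<\delta<1/2$ and $\lambda\in\R$. Writing $\{\cdot\}$ for the fractional part, let $\mathscr{P}_\delta(\lambda)$ be the set of primes $\ell$ with
\begin{equation}\label{EqnGood}
\{\ell\nu\}\le\{\ell\lambda\}\le1-\ell\delta .
\end{equation}
These primes are at most $1/\delta$. Put $g_\delta(\lambda)=\sum_{\ell\in\mathscr{P}_\delta(\lambda)}(\log\ell)/\ell$.

\begin{lemma}\label{LemmaGood} There is a constant $c_1$ such that, for every $\delta$, the set
$$
\mathscr{G}_\delta=\left\{\lambda\in[\nu/4,3\nu/4]\ :\ g_\delta(\lambda)\ge\tfrac12\log(1/\delta)-c_1\right\}
$$
is a finite union of intervals of total length at least $\nu/4$.
\end{lemma}
\begin{proof} The function $g_\delta$ is a step function. Take $\lambda$ uniformly at random in $[0,1]$. For $\ell\le1/\delta$, the event \eqref{EqnGood} has probability $1-\{\ell/n\}+O(\ell\delta)$. The average of $\{a/n\}$ over the reduced residues $a$ modulo $n$ is $1/2$. By Mertens's theorem in progressions and Chebyshev's bound for $\sum_{\ell\le x}\log\ell$, the mean of $g_\delta$ is therefore $\frac12\log(1/\delta)+O(1)$.

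The $k$-th Fourier coefficient of the indicator function of an arc is $O(1/|k|)$. For distinct primes $\ell,\ell'$, only the frequencies divisible by $\ell\ell'$ contribute to the covariance of the two events \eqref{EqnGood}, so this covariance is $O(1/(\ell\ell'))$. Thus the variance of $g_\delta$ is
$$
\ll\sum_\ell\frac{(\log\ell)^2}{\ell^2}+\Big(\sum_\ell\frac{\log\ell}{\ell^2}\Big)^2\ll1,
$$
and Chebyshev's inequality gives the result.
\end{proof}

An integer $m\ge d$ together with rational numbers $\eta>0$ and $\lambda_1,\dots,\lambda_m$ will be called \emph{admissible} if, with $\delta=(m+1)\eta$, we have
$$
\delta\le\nu/4,\qquad\lambda_i\in\mathscr{G}_\delta,\qquad|\lambda_i-\lambda_{i'}|\ge\delta\ \mbox{ for }i\ne i'.
$$

Let $c_2=3\max_j|\theta_j|$. Fix a smooth radial function $\chi:\C\to[0,1]$ which is $0$ for $|z|\le c_2$ and $1$ for $|z|\ge2c_2$. Let $L$ be a number field containing the $\theta_j$. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, put $U_v=\max\{1,|u|_v\}$, and set
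$$
(s_v,\kappa_v)=\begin{cases}(0,1)&\mbox{if $v$ is finite and }|u|_v\le1,\\ (1,1)&\mbox{if $v$ is finite and }|u|_v>1,\\ (\chi(u),\eta^{-1/2})&\mbox{if $v$ is Archimedean.}\end{cases}
$$
These quantities depend only on the place of $\Q$ below $v$. For a non-zero $\ba=(a_1,\dots,a_m,b_1,\dots,b_d)$ in $L^{m+d}$ define
$$
\|\ba\|_v=\max_{i,j}\left\{\big|a_i-s_v(b_1+\dots+b_d)\big|_v\,|u|_v^{\lambda_i}\,U_v^{\eta},\ \ \kappa_v\,|b_j|_v\,|1-\theta_j/u|_v^{-\nu}\,U_v^{-m\eta/d}\right\}
$$
and
$$
\fh(\ba)=\sum_v\frac{[L_v:\Q_v]}{[L:\Q]}\log\|\ba\|_v.
$$
This height is unchanged when $L$ is enlarged or $\ba$ is rescaled.

\begin{proposition}\label{PropHeight} For admissible data and every non-zero $\ba\in(\Qa)^{m+d}$ we have
$$
\fh(\ba)\ge-\tfrac12\log(1/\eta)-O\big(m\log(2m)+\eta H\big).
$$
\end{proposition}

We prove this in the next two subsections.

\subsection{A semistable bundle} Consider the following $\Q$-divisors on $\PP^1$, with coordinate $z$:
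$$
A_i=\lambda_i[0]-(\lambda_i+\eta)[\infty],\qquad M_j=\nu[0]-\nu[\theta_j]+\frac{m\eta}{d}[\infty],\qquad Z=\eta[u].
$$
Let $\pi:Y\to\PP^1$ be a connected Galois cover over $\Qa$ on which they become integral. We omit $\pi^*$ from the notation, and we divide all degrees and lengths on $Y$ by $\deg\pi$. Let
$$
\Omega_0=\PP^1\smallsetminus[\infty],\qquad\Omega_1=\PP^1\smallsetminus\big([0]\cup[\theta_1]\cup\dots\cup[\theta_d]\big).
$$
Let $V$ be the sheaf of tuples $\mathbf{t}=(t_1,\dots,t_m,x_1,\dots,x_d)$ of rational functions on $Y$ such that
\begin{equation}\label{EqnV}
x_j\in\cO(M_j),\qquad t_i\in\cO(A_i)\mbox{ over }\Omega_0,\qquad t_i-\sum_jx_j\in\cO(A_i)\mbox{ over }\Omega_1.
\end{equation}
It is an extension of $\bigoplus_j\cO(M_j)$ by $\bigoplus_i\cO(A_i)$, and it has degree $0$.

Given a non-zero constant vector $\ba$, let $V_\ba$ be the sheaf of pairs $(\mathbf{t},y)$ such that
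\begin{equation}\label{EqnVa}
y\in\cO(Z),\qquad\mathbf{t}\in V\mbox{ away from }Z,\qquad\mathbf{t}-y\ba\in V\mbox{ near }Z.
\end{equation}
It is an extension of $\cO(Z)$ by $V$, of degree $\eta$ and rank $r=m+d+1$.

\begin{lemma}\label{LemmaStable} The vector bundle $V_\ba$ is semistable.
\end{lemma}
\begin{proof} Call a subsheaf \emph{rational} if its generic fibre is defined over $\Qa(z)$. We first show that
\begin{equation}\label{EqnGap}
\deg W\le-\eta\quad\mbox{for every rational subbundle }0\ne W\subsetneq V.
\end{equation}
Let $W'=W\cap\bigoplus_i\cO(A_i)$, and let $W''$ be the image of $W$ in $\bigoplus_j\cO(M_j)$. Then $\deg W'\le-\eta\,\mathrm{rk}\,W'$ and $\deg W''\le(m\eta/d)\,\mathrm{rk}\,W''\le m\eta$. If either bound can be improved by $\delta$, then $\deg W\le m\eta-\delta=-\eta$ and we are done.

Let $f_I\in\Qa(z)$ be Pl\"ucker coordinates of $W'$. Then $\deg W'$ is at most the degree of the coefficientwise minimum of the divisors $\dv f_I+\sum_{i\in I}A_i$ with $f_I\ne0$. Each of them has degree $-\eta\,\mathrm{rk}\,W'$. If the generic fibre of $W'$ is not a coordinate subspace, two of these sets $I$ differ by exchanging one element. The corresponding coefficients at $0$ differ by at least $\delta$, because $\delta\le|\lambda_i-\lambda_{i'}|\le1/2$ for $i\ne i'$. So the bound for $\deg W'$ improves by $\delta$. The same argument applies to $W''$, using the coefficients at the $\theta_j$ and $\delta\le\nu\le1/2$.

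We may therefore assume that $W'$ and $W''$ are generically coordinate subspaces, with index sets $I$ and $J$. If $J$ is empty then \eqref{EqnGap} is clear. If $\#I=m$ then $\#J<d$ and $\deg W\le-m\eta/d\le-\eta$. Otherwise choose $i\notin I$. On $W$ we have $t_i=\sum_{j\in J}f_jx_j$ for certain $f_j\in\Qa(z)$. Fix $j\in J$. A local section $x$ of $W''\cap\cO(M_j)$ satisfies $f_jx\in\cO(A_i)$ over $\Omega_0$ and $(f_j-1)x\in\cO(A_i)$ over $\infty$. No polynomial takes the value $0$ at $0$ and the value $1$ at $\infty$, so one of the following holds:
\begin{itemize}
\item $f_j$ has a pole at a point other than $0$ and $\infty$;
\item $f_j$ does not vanish at $0$;
\item $f_j-1$ does not vanish at $\infty$.
\end{itemize}
Accordingly, the colength of $W''\cap\cO(M_j)$ in $\cO(M_j)$ is at least $1-\nu$, $\nu-\lambda_i$, or $\lambda_i$. All three numbers are at least $\delta$, so the bound for $\deg W''$ improves by $\delta$. This proves \eqref{EqnGap}.

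The Galois group of $\pi$ acts on $V_\ba$ coordinatewise. The maximal destabilizing subbundle is invariant, hence rational. As $\deg V_\ba>0$, it suffices to prove $\deg W\le0$ for every rational subbundle $0\ne W\subsetneq V_\ba$. If $W\supseteq V$ then $W=V$. If $0\ne W\cap V\ne V$ then $\deg W\le-\eta+\eta=0$ by \eqref{EqnGap}. If $W\cap V=0$ then $W$ has rank one, and we use the map $V_\ba\to V(Z)$ sending $(\mathbf{t},y)$ to $\mathbf{t}$. If it is non-zero on $W$, then \eqref{EqnGap} again gives $\deg W\le0$. If it is zero on $W$, then $y$ is regular by \eqref{EqnVa}, so $W$ embeds in $\cO_Y$.
\end{proof}

\subsection{Proof of Proposition \ref{PropHeight}} We use the arithmetic Bogomolov inequality in the following form. Recall that the $L^2$-norm of a $1$-form on a Riemann surface does not depend on a choice of conformal metric.

\begin{lemma}\label{LemmaBog} Let $\cY$ be a regular projective arithmetic surface over $O_L$ with geometrically connected generic fibre. Let $\bE$ be a Hermitian vector bundle of rank $r$ on $\cY$ which is semistable on the geometric generic fibre. Suppose that it has a filtration whose quotients are line bundles $\bL_1,\dots,\bL_r$, which we give the induced metrics. For $\sigma:L\to\C$, let $\beta_\sigma$ be the off-diagonal part of the $\bar\partial$-operator in the orthogonal splitting of the filtration. Then, for an absolute constant $c_0$,
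$$
\sum_k\bL_k^2-\frac1r\Big(\sum_k\bL_k\Big)^2\le c_0\sum_\sigma\|\beta_\sigma\|_{L^2}^2 .
$$
\end{lemma}
\begin{proof} The main theorem of \cite{Moriwaki} states that $2r\,\widehat{c}_2(\bE)\ge(r-1)\,\widehat{c}_1(\bE)^2$, that is, $2\,\widehat{\mathrm{ch}}_2(\bE)\le\widehat{c}_1(\bE)^2/r$. In a short exact sequence with induced metrics, $\widehat{c}_1$ is additive and $\widehat{\mathrm{ch}}_2$ is additive up to a Bott--Chern form. That form is an absolute constant times $\mathrm{tr}(\beta\wedge\beta^*)$, where $\beta$ is the second fundamental form \cite{BottChern}; see also \cite{Tamvakis}. Apply this at each step of the filtration. The second fundamental forms that occur are the columns of $\beta_\sigma$.
\end{proof}

Fix $\ba$. At a finite place, $\|\ba\|_v$ is a rational power of the residue characteristic, and it equals $1$ for almost all $v$. After enlarging $L$ and rescaling $\ba$, we may assume
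\begin{equation}\label{EqnNormalized}
\|\ba\|_v=1\quad\mbox{for all finite }v.
\end{equation}

\emph{Step 1: the model.} Write $u=u_0/u_1$ in lowest terms, and put $c=u_0u_1^dF(u)\in\Z$ and $z'=(z-u)/c$. Then $\log|c|\ll H$, and $c/u$ and all the $c/(u-\theta_j)$ are algebraic integers.

Let $k$ be a common denominator of $\nu$, $\eta/d$ and the $\lambda_i$. Take for $Y$ the cover obtained by adjoining $k$-th roots of $z$, $z'$ and the $z-\theta_j$, together with the finitely many radicals $\varphi_0,\varphi_1$ of Step 2. Enlarge $L$ so that $Y$ and these functions are defined over $L$, and so that $\ell^{1/\ell}\in L$ for all primes $\ell\le1/\delta$. Let $\cY$ be a regular projective model of $Y$ over $O_L$ on which both $z$ and $z'$ define morphisms to $\PP^1_{O_L}$.

From now on $[0]$, $[\theta_j]$, $[\infty]$ denote sections of the $z$-line over $O_L$, while $[u]$ denotes the zero section of the $z'$-line. Then $A_i$, $M_j$ and $Z$ pull back to Cartier divisors on $\cY$. As the $\theta_j$ are integral, $\Omega_0$ and $\Omega_1$ cover the $z$-line over $O_L$. Hence \eqref{EqnV} defines a vector bundle $\cV_0$ on $\cY$.

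We claim that $\ba$ is a section of $\cV_0$ near $Z$. Let $P$ be a closed point of $Z$, lying over the finite place $v$. Since $z'$ vanishes at $P$, the functions $z/u$ and $(z-\theta_j)/(u-\theta_j)$ are units at $P$. If $|u|_v\le1$, then $P$ lies over $\Omega_0$, and the constants $u$, $u-\theta_j$, $1$ are local equations for $[0]$, $[\theta_j]$, $[\infty]$ at $P$. If $|u|_v>1$, then $P$ lies over $\Omega_1$, and the local equations are $1$, $1$, $1/u$. In both cases the conditions \eqref{EqnV} at $P$ follow from \eqref{EqnNormalized}.

\emph{Step 2: Frobenius.} Up to sign, the extension class of $\cV_0$ has components $e_{ij}\in H^1(\cY,\cO(D_{ij}))$ given by the \v{C}ech cocycle $1$ over $\Omega_0\cap\Omega_1$, where
$$
D_{ij}=A_i-M_j=(\lambda_i-\nu)[0]+\nu[\theta_j]-(\lambda_i+\eta+m\eta/d)[\infty].
$$
We show that $e_{ij}$ is divisible by $\ell^{1/\ell}$ for each $\ell\in\mathscr{P}_\delta(\lambda_i)$.

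Put $a=\lfloor\ell\lambda_i\rfloor$ and $b=\lfloor\ell\nu\rfloor$. Write $(z-\theta_j)^b=P_0+P_1$ in $O_L[z]$, where $P_0$ collects the terms of degree at least $b-a$. Let $\varphi_0$ and $\varphi_1$ be $\ell$-th roots of $P_0/(z-\theta_j)^b$ and $P_1/(z-\theta_j)^b$. By \eqref{EqnGood} and $\eta+m\eta/d\le\delta$, we have
\begin{align*}
\dv(\varphi_0^\ell)+\ell D_{ij}&\ge\big(\{\ell\lambda_i\}-\{\ell\nu\}\big)[0]+\{\ell\nu\}[\theta_j]\ge0&&\mbox{over }\Omega_0,\\
\dv(\varphi_1^\ell)+\ell D_{ij}&\ge\big(1-\{\ell\lambda_i\}-\ell\delta\big)[\infty]\ge0&&\mbox{over }\Omega_1.
\end{align*}
For the second line, note that $z^{-b}P_1\in z^{-a-1}O_L[1/z]$ and that $1-\theta_j/z$ is a unit on $\Omega_1$. Thus $\varphi_0+\varphi_1$ is a coboundary. Over $\Omega_0\cap\Omega_1$ both functions are regular and $\varphi_0^\ell+\varphi_1^\ell=1$, so that $(1-\varphi_0-\varphi_1)^\ell$ is divisible by $\ell$. Since $\cY$ is normal, $1-\varphi_0-\varphi_1$ is divisible by $\ell^{1/\ell}$ there, as required.

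Define
$$
\gamma_i=\prod_{\ell\in\mathscr{P}_\delta(\lambda_i)}\ell^{1/\ell}\qquad\mbox{and}\qquad\gamma=\prod_{\ell\le1/\delta}\ell^{1/\ell}.
$$
The factors are pairwise coprime, so $e_{ij}$ is divisible by $\gamma_i$. Therefore $\cV_0$ is the pushout of an extension
$$
0\to\bigoplus_i\gamma_i\cO(A_i)\to\cV\to\bigoplus_j\cO(M_j)\to0,
$$
and $\gamma\cV_0\subseteq\cV\subseteq\cV_0$. By Step 1, $\gamma\ba$ is a section of $\cV$ near $Z$. So \eqref{EqnVa}, with $\cV$ and $\gamma\ba$ in place of $V$ and $\ba$, defines an extension $\mathcal{E}$ of $\cO(Z)$ by $\cV$. Its geometric generic fibre is $V_{\gamma\ba}$, which is semistable by Lemma \ref{LemmaStable}. Admissibility and Mertens's theorem give
\begin{equation}\label{EqnGamma}
\log\gamma_i\ge\tfrac12\log(1/\eta)-O(\log(2m)),\qquad\log\gamma\le\log(1/\eta)+O(1).
\end{equation}

\emph{Step 3: the metrics.} Fix $\sigma:L\to\C$ and let $\rho=\frac12\min\{|u|,|u-\theta_1|,\dots,|u-\theta_d|\}$. This number does not depend on $\sigma$, and $|\log\rho|\ll H$ by Liouville's inequality. Define smooth metrics on our line bundles by prescribing the norm of the rational section $1$:
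\begin{gather*}
\|1\|_{A_i}=|z|^{\lambda_i}(1+|z|^2)^{\eta/2},\qquad\|1\|_{M_j}=\eta^{-1/2}\,|1-\theta_j/z|^{-\nu}(1+|z|^2)^{-m\eta/(2d)},\\
\|1\|_Z=\|\gamma\ba\|_\sigma\left(\frac{|z-u|^2}{|z-u|^2+\rho^2}\right)^{\eta/2}.
\end{gather*}
Fix a smooth $\psi_0:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and put
$$
\psi(z)=\psi_0\big(\eta\log(\rho/|z-u|)\big).
$$
Given $(\mathbf{t},y)$, write $\mathbf{t}-\psi y\gamma\ba=(t_1',\dots,t_m',x_1',\dots,x_d')$. The coordinates $t_i'-\chi\sum_jx_j'$, $x_j'$ and $y$ identify $\mathcal{E}_\sigma$ smoothly with the direct sum of the $\cO(A_i)$, the $\cO(M_j)$ and $\cO(Z)$. We give $\mathcal{E}_\sigma$ the orthogonal sum metric. These metrics are compatible with complex conjugation.

The non-zero entries of $\beta_\sigma$ are of two kinds. There are $md$ entries $\bar\partial\chi$, mapping $\cO(M_j)$ to $\cO(A_i)$. On the support of $\bar\partial\chi$ we have $\|1\|_{A_i}/\|1\|_{M_j}\ll\eta^{1/2}$, so they contribute $O(m\eta)$ to $\|\beta_\sigma\|_{L^2}^2/\deg\pi$.

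The other $m+d$ entries have source $\cO(Z)$. They are $\gamma(a_i-\chi\sum_jb_j)\,\bar\partial\psi$ and $\gamma b_j\,\bar\partial\psi$, and they are supported in the disc $|z-u|\le\rho$. On this disc $|z|$, $|z-\theta_j|$ and $1+|z|^2$ are within bounded factors of their values at $u$. If $\chi$ is not constant on the disc, then $2c_2/3\le|u|\le4c_2$, and so $|b_j|\ll\|\ba\|_\sigma$ for all $j$. Hence, throughout the disc,
$$
\Big|a_i-\chi\sum_jb_j\Big|\cdot\|1\|_{A_i}\ll\|\ba\|_\sigma\qquad\mbox{and}\qquad|b_j|\cdot\|1\|_{M_j}\ll\|\ba\|_\sigma .
$$
On the support of $\bar\partial\psi$ we have $e^{-1/\eta}\le|z-u|/\rho\le1$, so $\|1\|_Z\gg\|\gamma\ba\|_\sigma$ there. Also $|\partial\psi/\partial\bar z|\ll\eta/|z-u|$, so the integral of $|\partial\psi/\partial\bar z|^2$ over $\C$ is $O(\eta)$. Altogether
\begin{equation}\label{EqnBeta}
\|\beta_\sigma\|_{L^2}^2\ll m\eta\deg\pi .
\end{equation}

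\emph{Step 4: intersection numbers.} We divide all intersection numbers on $\cY$ by $[L:\Q]\deg\pi$. Let $\mathbf{1}$ be the trivial bundle with $\|1\|=e^{-1}$, so that $\mathbf{1}^2=0$ and $\mathbf{1}\cdot\bL=\deg\mathcal{L}$. Let $\bH$ be $\cO([\infty])$ with $\|1\|=(1+|z|^2)^{-1/2}$, and let $\bH_u$ be $\cO([u])$ with $\|1\|=|z'|(|z'|^2+\rho^2/c^2)^{-1/2}$. Both are pulled back from a projective line, and the projection formula gives
$$
\bH^2=\tfrac12,\qquad\bH_u^2=\tfrac12+\log(\rho/|c|)=O(H).
$$
Principal arithmetic divisors are numerically trivial. So, by \eqref{EqnNormalized}, the quotients $\gamma_i\cO(A_i)$, $\cO(M_j)$ and $\cO(Z)$ of $\bE$ are numerically equivalent to
$$
-\eta\bH-(\log\gamma_i)\mathbf{1},\qquad\frac{m\eta}{d}\bH-\frac12\log(1/\eta)\,\mathbf{1},\qquad\eta\bH_u-\big(\fh(\ba)+\log\gamma\big)\mathbf{1}.
$$
The multiples of $\bH$ cancel in the sum of all the quotients. We apply Lemma \ref{LemmaBog} and \eqref{EqnBeta}, discard the positive terms involving $\bH^2$, and divide by $2\eta$. The result is
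$$
\Big(1-\frac1r\Big)\Big(\frac\eta2\bH_u^2-\fh(\ba)-\log\gamma\Big)+\Big(1+\frac1r\Big)\sum_i\log\gamma_i-\frac12\Big(m-\frac dr\Big)\log\frac1\eta\le O(m).
$$
By \eqref{EqnGamma} and $m+d=r-1$, the last two terms on the left add up to at least
$$
\frac12\Big(1-\frac1r\Big)\log\frac1\eta-O(m\log(2m)).
$$
Therefore $\fh(\ba)\ge\frac12\log(1/\eta)-\log\gamma-O(m\log(2m)+\eta H)$. The bound for $\log\gamma$ in \eqref{EqnGamma} now gives Proposition \ref{PropHeight}. \qed

\subsection{The box principle} Let $\Sigma$ be the set of primes with $|v_p(u)|>B$, and put
$$
\omega=\#\Sigma,\qquad\Theta=\prod_{p\in\Sigma}\lceil\log p\rceil,\qquad X=\log(RH),\qquad T=\sqrt{X\log X}.
$$
It is enough to prove
\begin{equation}\label{EqnGoal}
\log H\le2\log(B\Theta)+2\omega+O(T).
\end{equation}
Indeed, $T\ll\sqrt{\log R\log\log R}+\sqrt{\log H\log\log H}$, and the second term is absorbed by the left side of \eqref{EqnGoal}. As \eqref{EqnGoal} is trivial when $H\le X^2$, we assume $H>X^2$.

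Let $m=\lceil X/T\rceil$, choose a rational $\eta$ with $4dT\le\eta H\le5dT$, and let $\delta=(m+1)\eta$. Then
\begin{equation}\label{EqnParameters}
m\log(2m)+\eta H\ll T,\qquad m\eta H\ge4dX,\qquad1/H\le\eta<\delta\ll X/H.
\end{equation}
Since $H$ is large, $m\ge d$ and $\delta\le\nu/4$.

\emph{The exponents.} Cover $[\nu/4,3\nu/4]$ by at most $BX$ intervals of length $1/(BX)$. For each $p\in\Sigma$, cut $[0,1)$ into $\lceil\log p\rceil$ equal intervals. Sort the $\lambda\in\mathscr{G}_\delta$ according to the intervals containing $\lambda$ and the numbers $\{\lambda v_p(u)\}$ for $p\in\Sigma$. Each class is a finite union of intervals, and by Lemma \ref{LemmaGood} one of them has measure $\gg1/(BX\Theta)$. Let $\Lambda$ be a maximal set of rational numbers in this class with mutual distances at least $\delta$. Then
\begin{equation}\label{EqnLambda}
\frac{H}{BX^2\Theta}\ll\#\Lambda\le H.
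\end{equation}
Put $Q=\lfloor\#\Lambda/(2m)\rfloor$. If $Q=0$ then \eqref{EqnGoal} follows from \eqref{EqnLambda}, so we assume $Q\ge1$.

For a prime $p$, let $\phi_p$ be the minimum over $\lambda\in\Lambda$ of $\{\lambda v_p(u)\}$ if $p\in\Sigma$, and of $\lambda v_p(u)$ if $p\notin\Sigma$. Put $\xi_p=p^{-\phi_p}$, and define $\xi_\infty$ by
$$
\xi_\infty\prod_p\xi_p=e^{\omega+1}/Q.
$$
For $\lambda\in\Lambda$ let $q_\lambda=\prod_{p\in\Sigma}p^{-\lfloor\lambda v_p(u)\rfloor}$. The ratio $\xi_p/(|q_\lambda|_p|u|_p^\lambda)$ lies in $[1,e]$ for $p\in\Sigma$, and in $[1,p^{|v_p(u)|/(BX)}]$ for $p\notin\Sigma$. The product of all these ratios is at most $e^\omega R^{1/X}\le e^{\omega+1}$. By the product formula we obtain
\begin{equation}\label{Eqnq}
|q_\lambda|_p\,|u|_p^\lambda\le\xi_p\ \mbox{ for all }p,\qquad q_\lambda|u|^\lambda\le Q\,\xi_\infty .
\end{equation}

\emph{The last $d$ coordinates.} Let $K=\Q(\theta_1)$. For a place $w$ of $K$ above the place $v$ of $\Q$, put
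$$
\tau_w=\xi_v\,\kappa_v^{-1}\,|1-\theta_1/u|_w^{\nu}\,U_v^{m\eta/d}.
$$
From the product formula, \eqref{EqnParameters} and $Q\le H$ we get
$$
\prod_w\tau_w^{[K_w:\Q_v]}=\big(e^{\omega+1}\eta^{1/2}/Q\big)^d\,e^{m\eta H}\ge H^{-3d/2}(RH)^{4d}.
$$

Suppose that $w$ lies above a prime $p\nmid R\disc(F)$. Then $|u|_p=\xi_p=1$, and $F$ is separable modulo $p$. If $|u-\theta_1|_w<1$, it follows that $|u-\theta_1|_w=|F(u)|_p$. Since $n$ divides $v_p(F(u))$, the number $\tau_w$ is an integral power of $p$ in any case. This is the only place where the hypothesis on $F(u)$ is used.

Hence the conditions $|b|_w\le\tau_w$ at the finite places define a fractional ideal $\mathfrak{b}$ of $K$ whose norm is at most $|R\disc(F)|^d\prod_{w\nmid\infty}\tau_w^{-[K_w:\Q_v]}$. Consider the region of $K\otimes\R$ given by $|b|_w\le\tau_w/2$ for $w|\infty$. By averaging, some translate of it contains $\gg R^{-d}\prod_w\tau_w^{[K_w:\Q_v]}\ge H^2$ points of $\mathfrak{b}$. As $H$ is large, we can choose a set $\mathscr{X}$ of $2Q$ of these points. The difference $b$ of any two of them satisfies
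\begin{equation}\label{Eqnb}
|b|_w\le\tau_w\quad\mbox{for all places }w\mbox{ of }K.
\end{equation}

\emph{The first $m$ coordinates.} Let $\lambda\in\Lambda$ and $b\in K$, and write $\mathrm{Tr}$ for the trace from $K$ to $\Q$. By the Chinese remainder theorem, the $a\in\Q$ with
\begin{equation}\label{Eqna}
|a-s_p\mathrm{Tr}(b)|_p\le|q_\lambda|_p\quad\mbox{for all primes }p
\end{equation}
form a coset of $q_\lambda\Z$. Thus $f_\lambda(b)=(a-s_\infty\mathrm{Tr}(b))/q_\lambda$ defines a homomorphism $f_\lambda:K\to\R/\Z$.

Cut $\R/\Z$ into $Q$ equal arcs. By Cauchy--Schwarz, for each $\lambda$ there are at least $(2Q)^2/Q-2Q=2Q$ ordered pairs of distinct elements of $\mathscr{X}$ whose images under $f_\lambda$ lie in the same arc. There are fewer than $4Q^2$ pairs in total. So some pair has this property for at least $\#\Lambda/(2Q)\ge m$ values of $\lambda$. Let $\lambda_1,\dots,\lambda_m$ be among these values, and let $b\ne0$ be the difference of the pair. For each $i$ we get $a_i\in\Q$ satisfying \eqref{Eqna} with $\lambda=\lambda_i$, and also
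\begin{equation}\label{EqnaInfty}
|a_i-s_\infty\mathrm{Tr}(b)|\le q_{\lambda_i}/Q.
\end{equation}

The data $m,\eta,\lambda_1,\dots,\lambda_m$ are admissible. Let $b_j$ be the image of $b$ under $\theta_1\mapsto\theta_j$, and let $\ba=(a_1,\dots,a_m,b_1,\dots,b_d)$. By \eqref{Eqnq}--\eqref{EqnaInfty}, the norm of $\ba$ is at most $\xi_vU_v^\eta$ at every place above a given place $v$ of $\Q$. Hence
$$
\fh(\ba)\le\omega+1-\log Q+\eta H\le-\log H+\log(B\Theta)+\omega+O(T),
$$
where we used \eqref{EqnParameters} and \eqref{EqnLambda}. On the other hand, Proposition \ref{PropHeight} and \eqref{EqnParameters} give
$$
\fh(\ba)\ge-\tfrac12\log H-O(T).
$$
Together these two bounds give \eqref{EqnGoal}, and Theorem \ref{ThmMain} is proved. \qed

\section{Proof of the corollaries}

Let $E$ have a rational isogeny of prime degree $q$, and let $j$ be its $j$-invariant. By Proposition 2.1 of \cite{Silverman} we have $12h(E)\le h(j)+\log\Delta'+O(1)$, where $\Delta'$ is $\Delta$ divided by the denominator of $j$. The exponents in the factorization of $\Delta'$ are absolutely bounded, by minimality. Since $h(E)$ is bounded below, this gives
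\begin{equation}\label{Eqnhj}
h(E)\ll h(j)+\log N.
\end{equation}
So we may discard finitely many values of $j$. We assume $j\ne0,1728$. By Mazur's theorem \cite{Mazur}, discarding an explicit finite list of further values, we may also assume $q\in\{2,3,5,7,13\}$.

For these $q$, the classical parametrization of $X_0(q)$ (see \cite{Maier}) provides $u\in\Q^\times$ with
\begin{equation}\label{Eqnj}
j-j_0=F(u)\,G(u)^n/u,
\end{equation}
where the data are as follows:
$$
\begin{array}{c|c|c|l|l}
q&j_0&n&F(z)&G(z)\\ \hline
2&1728&2&z+64&z-8\\
3&0&3&z+27&z+3\\
5&1728&2&z^2+22z+125&z^2+4z-1\\
7&0&3&z^2+13z+49&z^2+5z+1\\
13&0&3&z^2+5z+13&z^4+7z^3+20z^2+19z+1
\end{array}
$$
In each row $F$ is irreducible, and $FG^n$ is monic of degree $q+1$ with constant term a power of $q$.

Let $p\ne q$ be a prime. If $v_p(u)\ne0$, then \eqref{Eqnj} gives $v_p(j)\le-|v_p(u)|$. Therefore
\begin{equation}\label{Eqnvu}
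|v_p(u)|\le v_p(\Delta)\quad\mbox{for all }p\ne q.
\end{equation}
If moreover $p\nmid N$, then $v_p(u)=0$. In this case the formulas $j=\pm c_4^3/\Delta$ and $j-1728=\pm c_6^2/\Delta$ show that $n$ divides $v_p(j-j_0)$, and hence $v_p(F(u))$. So Theorem \ref{ThmMain} applies with $R=qN$. Also, \eqref{Eqnhj} and \eqref{Eqnj} give $h(E)\ll h(u)+\log N$.

For Corollary \ref{Coro1} take $B=1$. For each $\epsilon>0$ we have $\sum_{p|R}\log\log(3p)\le\epsilon\log R+O_\epsilon(1)$, and the result follows.

For Corollary \ref{Coro2} we use the following theorem of Pasten, from Section 16 of \cite{PastenShimura} (see also Section 2 of \cite{PastenPrime}). If $E$ is semistable outside $S$ and has at least two bad primes outside $S$, then
$$
\prod_{p|N,\ p\notin S}v_p(\Delta)\ll_SN^6.
$$
Choose $B$ with $\log B=\sqrt{\log N\log\log N}$. By \eqref{Eqnvu}, the number of primes with $|v_p(u)|>B$ is $O_S(\log N/\log B)$. This remains true, trivially, when there is at most one bad prime outside $S$. Each of these primes contributes $O(\log\log N)$ to the sum in Theorem \ref{ThmMain}. Thus $\log\max\{1,h(u)\}\ll_S\sqrt{\log N\log\log N}$, which proves Corollary \ref{Coro2}.

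\section{Acknowledgments}

This paper was written by an AI model, starting from \cite{PastenSzpiro}. Several of its ingredients are borrowed. The box principle for many fractional powers of one number is due to Zhang and Pasten; we know \cite{Zhang} only through the account in \cite{PastenABC}. An earlier use of fractional powers is Bombieri's \cite{Bombieri}. Applying the Bogomolov inequality to an extension class follows Soul\'e \cite{Soule}, and passing to a cover in order to handle $\Q$-divisors is standard for parabolic bundles. Making a cohomology class divisible on a finite cover by means of Frobenius is a known device, see for instance \cite{Bhatt}. Savings from primes selected by fractional parts go back at least to Chudnovsky \cite{Chudnovsky}. The separation of large and small exponents in Corollary \ref{Coro2} follows \cite{PastenPrime}.

\end{document}
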